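\documentclass{article}

\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[top=2cm, bottom=2cm, left=3cm, right=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Propagation speed of an infection in an ideal gas, with bounded or Maxwellian velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Particles of a Poisson gas move along straight lines and pass on an infection whenever they come within unit distance. For isotropic bounded velocities we prove a shape theorem at every density below the percolation threshold. When all particles have speed one and the density $\lambda$ is small, the front has speed $1+\exp(-\Theta(\log^2\lambda))$ in the plane, and speed exactly one in dimension three and higher. For Maxwellian velocities the infected region is asymptotically a ball of radius $t\sqrt{2d\log t}$.
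\end{abstract}

\medskip
\noindent{Classification (MSC 2020) Primary: 60K35; Secondary: 60D05, 82C22, 92D30}

\section{Introduction and results}

A disease, a reaction or a message can cross a population of moving individuals in two ways. It is carried by an individual, and it jumps from one individual to another when they are close. If the population is too sparse for the contact graph to percolate, jumps alone lead nowhere, and the speed of the front results from the combination of the two mechanisms.

We are interested in the case where the individuals fly freely, like the molecules of an ideal gas. This is also a basic mobility model for wireless networks \cite{JMR}. The dynamics contains no noise. Each particle keeps its velocity forever, so the medium has long range correlations in time, and a few particles with exceptional velocities can drive the whole front.

Two questions are addressed here: whether the front has an asymptotic speed, and whether the jumps make it faster than the particles which carry it.

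The model is the following. Let $d\geq2$. A \emph{line} is a pair $a=(x_a,v_a)\in\R^d\times\R^d$, and its position at time $t$ is $a(t)=x_a+tv_a$. The \emph{particles} are the points of a Poisson process $\omega$ of lines with intensity
\[ \nu(dx\,dv)=\lambda\,dx\,m(dv)\ , \]
where $m$ is a rotation invariant probability measure. The law of $\omega$ is invariant under rotations and under translations in space and time.

A \emph{journey} consists of particles $a_1,\dots,a_n$ and times $t_0\leq\dots\leq t_n$ such that
\[ |a_i(t_i)-a_{i+1}(t_i)|\leq1\ ,\qquad 1\leq i<n\ . \]
We picture a token which rides $a_i$ during $[t_{i-1},t_i]$, and we write $(a_1,t_0)\to(a_n,t_n)$. By erasing loops, the particles of a journey can always be taken distinct. Let $a_0$ be the particle closest to the origin at time $0$. A particle $b$ is \emph{infected} at time $t$ if $(a_0,0)\to(b,t)$. The outer and inner radii of the infection are
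\[ R^+(t)=\sup\{|b(t)|: b \text{ infected at time } t\}\ ,\qquad R^-(t)=\inf\{|b(t)|: b \text{ not infected at time } t\}\ . \]
We always assume $\lambda<\lambda_c$, the critical intensity of continuum percolation with connection distance $1$. Above $\lambda_c$ there is an infinite cluster, which the infection crosses instantaneously.

\subsection*{Partial review of related propagation models}

\subsubsection*{Diffusive carriers.}

For independent random walks on $\Z^d$, Kesten and Sidoravicius proved linear growth \cite{KS05} and then a shape theorem \cite{KS08}. The case where healthy particles are at rest had been treated in \cite{AMP,RS}, and linear growth for two different jump rates is due to Dauvergne and Sly \cite{DS}. In these models the steps of the walks keep supplying new randomness. Our particles have none after time $0$.

\subsubsection*{Ballistic carriers.}

The closest work is that of Jacquet, Mans and Rodolakis \cite{JMR}, who consider carriers of speed one in a large reflecting box. By counting journeys in expectation they obtain an upper bound on the propagation speed. It is finite when $\lambda$ times the volume of the unit ball is less than $1$, and for straight motion in the plane it has the form $1+O(\lambda^2)$. A one dimensional model with two velocities is analysed in \cite{BJMR}. If the order of the contacts in time is ignored, one is led to the connectivity of Poisson cylinders \cite{BT}. In dimension $d\geq2$ we are not aware of a proof that the speed exists, nor of a result deciding whether it exceeds one.

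\subsubsection*{Kinetic equations.}

At the mesoscopic level such fronts are modelled by reaction-transport equations. Bouin, Calvez and Nadin \cite{BCN} found travelling waves when the velocities are bounded, and an accelerating front, on the scale $t^{3/2}$, when they are Gaussian. A kinetic density contains arbitrarily large velocities at every point, whereas a bounded region of the gas does not. One therefore expects a slower front in the gas.

\subsection*{Statement of the main results}

\subsubsection*{Linear growth for bounded velocities}

We normalize the maximal speed to one, and assume that speeds close to it are not too rare: for some $\kappa>0$,
\begin{equation}\label{hypH}
m\{|v|\leq1\}=1\ ,\qquad m\{|v|\geq1-\eta\}\geq\eta^{\kappa}\quad\text{for all small }\eta>0\ .
\end{equation}
The uniform laws on the unit sphere and on the unit ball are examples.

\begin{theorem}\label{the:shape}
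Let $d\geq2$ and $0<\lambda<\lambda_c$, and assume \eqref{hypH}. There is a constant $c_*=c_*(\lambda,m)\in[1,\infty)$, nondecreasing in $\lambda$, such that almost surely
\[ \lim_{t\to\infty}\frac{R^-(t)}{t}=\lim_{t\to\infty}\frac{R^+(t)}{t}=c_*\ . \]
\end{theorem}

\subsubsection*{The speed at low density}

\begin{theorem}\label{the:speed}
Let $m$ be the uniform law on the unit sphere.
\begin{itemize}
\item[(i)] If $d=2$, then $c_*>1$ for every $\lambda\in(0,\lambda_c)$. There is a constant $C$ such that, for all small $\lambda$,
\[ \exp\big(-C\log^2\lambda\big)\leq c_*-1\leq\exp\big(-C^{-1}\log^2\lambda\big)\ . \]
\item[(ii)] If $d\geq3$, there is $\lambda_0(d)>0$ such that $c_*=1$ for all $\lambda\leq\lambda_0(d)$.
\end{itemize}
\end{theorem}

Thus in the plane the front always outruns its carriers, but by less than any power of the density. In higher dimension and at low density the jumps contribute nothing to the speed.

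\subsubsection*{Maxwellian velocities}

\begin{theorem}\label{the:maxwell}
Let $d\geq2$, $0<\lambda<\lambda_c$, and let $m$ be the standard Gaussian law. Almost surely
\[ \lim_{t\to\infty}\frac{R^-(t)}{t\sqrt{2d\log t}}=\lim_{t\to\infty}\frac{R^+(t)}{t\sqrt{2d\log t}}=1\ . \]
\end{theorem}

We do not treat anisotropic laws or the critical density. Nor do we identify the constant in the exponent of Theorem \ref{the:speed}(i), or the largest possible $\lambda_0$ in (ii).

\section{The counting lemma and the filling lemma}\label{sec:tools}

In this section $m$ either satisfies \eqref{hypH} or is Gaussian. We write $B(r)$ for the ball of radius $r$ about the origin, and $C,c$ for positive constants which may change from line to line. Events indexed by $t$ hold \emph{with overwhelming probability} (w.o.p.) if their complements have probability $O(t^{-A})$ for every $A$. By invariance, such an estimate holds simultaneously for polynomially many translates. By the Borel--Cantelli lemma, the events then hold almost surely for all large integers $t$.

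For instance, w.o.p.\ every ball of radius $t^{1/5}$ centred in $B(t^2)$ contains a particle at each time of $[0,t]$. So in Theorems \ref{the:shape} and \ref{the:maxwell} it is enough to bound $R^+$ from above and $R^-$ from below.

We use four standard facts.
\begin{itemize}
\item The lines with velocity in $U$ which come within distance $r$ of a given line $a$, during a given time interval of length $L$, have measure
\begin{equation}\label{flux}
\lambda\int_U\big(\alpha_dr^d+\alpha_{d-1}r^{d-1}L|v-v_a|\big)\,m(dv)\ ,
\end{equation}
where $\alpha_d$ is the volume of the unit ball of $\R^d$.
\item The Mecke formula \cite[Theorem 4.4]{LP}: for $F\geq0$, the expected sum of $F(a_1,\dots,a_k,\omega)$ over $k$-tuples of distinct particles equals $\int\E F(a_1,\dots,a_k,\omega\cup\{a_1,\dots,a_k\})\,d\nu^{\otimes k}$.
\item The BK inequality \cite{vdB}: the probability that increasing events $E_1,\dots,E_k$ are realized by disjoint sets of particles is at most $\prod\PP(E_i)$. It is stated in \cite{vdB} for bounded regions. Our events are realized by finitely many particles, so it extends to them by monotone convergence.
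\item For $\lambda<\lambda_c$, the probability that at time $0$ a cluster with at least $H$ particles meets $[0,1]^d$ is at most $Ce^{-cH}$ \cite[Section 10.1]{Pen}.
\end{itemize}

The first lemma bounds the number of jumps in a journey.

\begin{lemma}\label{lem:count}
For $0<\ep\leq1$ there is $C_\ep$ with the following property. For all $V\geq1$ and $t\geq1$, with probability at least $1-e^{-t}$, every journey which starts in $[0,1]^d$ at time $0$, ends by time $t$, and uses distinct particles of speed at most $V$, has at most $(\ep V+C_\ep)t$ particles.
\end{lemma}

\begin{proof}
Let $H\geq2$ be an integer and $0<\delta\leq1$. Let $q$ be the probability that some journey of $H$ distinct particles has all its contacts in $[0,2\delta]$, its first particle being in $[0,1]^d$ at the first contact. For $\delta=1$ the expected number of such $H$-tuples is finite, by \eqref{flux} and the Mecke formula. Hence, as $\delta\downarrow0$, these events decrease to the existence of such a chain at time $0$. So $q\leq Ce^{-cH}$ when $\delta$ is small enough in terms of $H$.

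Put $G=\lceil\ep Vt/H+2t/\delta\rceil$, and suppose that a journey as in the statement has at least $GH$ particles. Split the first $GH$ of them into $G$ consecutive groups of $H$. Call a group quick if its $H-1$ internal contacts span a time at most $\delta$. At most $t/\delta\leq G/2$ groups are not quick.

Say that the first contact of group $g$ occurs during $[j_g\delta,(j_g+1)\delta)$, with the token in $z_g+[0,1]^d$, $z_g\in\Z^d$. Since $0\leq j_1\leq\dots\leq j_G\leq G$, there are at most $4^G$ possible sequences $(j_g)$. With $z_0=0$ we have
\[ \sum_g|z_g-z_{g-1}|_1\leq C(Vt+GH)\leq CGH/\ep\ , \]
so there are at most $(CH/\ep)^{dG}$ sequences $(z_g)$. The quick groups realize disjointly translates of the event defining $q$. By the BK inequality, our journey exists with probability at most
\[ \big(8\,(CH/\ep)^d\,q^{1/2}\big)^G\ . \]
Choose $H$ large and then $\delta$ small. This is then at most $e^{-G}\leq e^{-t}$.
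\end{proof}

Under \eqref{hypH} we take $V=\ep=1$ and denote the resulting bound by $C_0t$. The journeys in the lemma then stay within distance $(C_0+1)t$ of their starting point.

We say that the gas \emph{fills the radius} $r(t)$ if, w.o.p., $(a,0)\to(b,t)$ for all particles $a,b$ with $a(0)\in[0,1]^d$ and $|b(t)-a(0)|\leq r(t)$.

\begin{lemma}\label{lem:fill}
There is $\gamma\in(1/2,1)$ such that the gas fills the radius $t-t^\gamma$.
\end{lemma}

\begin{proof}
W.o.p.\ the particles $a,b$ in question have speed at most $\log t$. By the Mecke formula it suffices to connect two fixed lines $a,b$ of this kind w.o.p., uniformly in $a$ and $b$. Split $\omega$ into independent processes $\omega',\omega''$ of intensity $\nu/2$. We use $\omega'$ to steer one token forward from $a$ and another one backward from $b$, and $\omega''$ to join them.

For some $\kappa_1>0$, all unit vectors $w$ and all small $\eta$, we have $m\{|v|\leq1,\ |v-w|\leq\eta\}\geq\eta^{\kappa_1}$. Set
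\[ L=t^{1/(4d)}\ ,\qquad\eta=L^{-1/(2\kappa_1+2)}\ , \]
and choose $\gamma\in(7/8,1)$ with $\eta t=o(t^\gamma)$.

W.o.p.\ the following holds for every $s\in[-t,2t]$, every line $\ell$ of speed at most $\log t$ with $|\ell(s)|\leq t^2$, and every unit vector $w$: during $[s,s+L]$ the line $\ell$ is in contact with a particle of $\omega'$ whose velocity satisfies $|v|\leq1$ and $|v-w|\leq\eta$. Indeed, there is a unit vector $w'$ with $|w'-w|\leq\eta/4$ and $|w'-v_\ell|\geq\eta/8$. Consider the lines with $|v|\leq1$ and $|v-w'|\leq\eta/16$ which come within $1/2$ of $\ell$ in the middle half of the interval. By \eqref{flux} they have measure at least $cL\eta^{\kappa_1+1}=cL^{1/2}$. A union bound over a net of polynomial size in $(s,\ell,w)$ proves the claim.

Consequently a token riding $\ell$ can perform a \emph{leg} of any duration $P\geq L$ in any direction $w$, with a displacement which differs from $Pw$ by at most
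\[ (1+|v_\ell|)L+1+\eta P\ . \]
Let $z$ be the midpoint of $a(0)$ and $b(t)$. Start from $(a,0)$ with a leg of duration $\max(L,|z-a(0)|)$ aimed at $z$. It ends within $2\eta t$ of $z$. Continue with legs of duration $20L$, each aimed at $z$. Such a leg turns a distance $\rho$ from $z$ into at most $|\rho-20L|+4L$. Hence the position $X(s)$ of the token stays within $50L$ of $z$ from time $(t-t^\gamma)/2+4\eta t$ until time $t$, and in particular throughout
\[ J=[t/2-t^\gamma/4,\ t/2+t^\gamma/4]\ . \]
Reversing time, we obtain a journey ending at $(b,t)$ whose position $Y(s)$ also stays within $50L$ of $z$ on $J$.

Fix $s$ in the first half of $J$, a point $x$ with $|x-X(s)|\leq1$, and a speed $u\in[1/2,1]$. The function $r\mapsto|Y(r)-x|-u(r-s)$ is nonnegative at $r=s$, negative at $r=s+210L$, and has jumps of size at most $1$. So it has modulus at most $1/2$ at some intermediate time, where at a jump either position of $Y$ may be used. The line leaving $x$ at time $s$ with speed $u$ is therefore in contact with the second journey at that time, provided its direction lies in a certain cap of radius $c/L$.

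For each $s$ we have found a set of lines of measure at least $cL^{1-d}$, each of which joins the two journeys. These sets are disjoint for times $s$ spaced by $500L$, because their lines have speed at least $1/2$. The union has measure at least $ct^\gamma L^{-d}\geq ct^{1/2}$ and depends only on $\omega'$. It contains a particle of $\omega''$ w.o.p.
\end{proof}

\section{Linear growth for bounded velocities}\label{sec:shape}

In this section we assume \eqref{hypH} and prove Theorem \ref{the:shape}. If the front is not faster than the particles, Lemma \ref{lem:fill} already gives the result. If it is faster, it keeps entering regions whose particles have not been examined, and this provides independence. Two lemmas make the alternative precise.

For $c_*\geq1$ consider the property
\begin{equation}\label{upper}
\text{almost surely, for every particle $a$,}\qquad\limsup_{t\to\infty}\ \frac1t\sup\{|b(t)|:(a,0)\to(b,t)\}\leq c_*\ .
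\end{equation}

\begin{lemma}\label{lem:alt}
Either \eqref{upper} holds with $c_*=1$, or the gas fills the radius $t+t^{1/2}$.
\end{lemma}

\begin{proof}
For $0<\ep<1$, let $S(n,\ep)$ be the event that some journey starts in the space-time cell $[0,n]^{1+d}$ and reaches distance $(1+\ep)n$ from its starting point within time $n$.

\medskip
\emph{First case: $\liminf_n\PP(S(n,\ep))=0$ for every $\ep$.} Take a journey of distinct particles which starts in a given unit cube at time $0$ and lasts at most $t$. Cut it into pieces. A piece ends as soon as its duration reaches $n$ or its displacement reaches $(1+\ep)n$, and in the second case we call it fast. A fast piece involves at least two particles. So the first, third, fifth, \dots\ fast pieces use disjoint sets of particles.

Put $k=\lceil\ep t/n\rceil$. If there are $k$ fast pieces, the first $k$ of them occur among the first $2k/\ep$ pieces. Given the cell of side $n$ in which a piece starts, there are boundedly many choices for the next one. By the BK inequality, a journey with $k$ fast pieces exists with probability at most
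\[ C^{k/\ep}\,\PP(S(n,\ep))^{k/2}\ . \]
This is at most $e^{-k}$ for a suitable $n\geq1/\ep$. Outside this event all displacements are at most $(t/n+k+1)(1+2\ep)n$. Letting $t\to\infty$ and then $\ep\to0$ gives \eqref{upper} with $c_*=1$.

\medskip
\emph{Second case: $\PP(S(n,\ep))\geq p>0$ for some $\ep$ and all large $n$.} For a unit vector $e$, let $S'(n,e)$ be the event that there is a journey $(a,0)\to(b,\sigma)$ inside $B(4n)$, with $\sigma$ an integer and
\[ \sigma\leq(1+\ep/4)n\ ,\qquad|a(0)|\leq\ep n/8\ ,\qquad|b(\sigma)-(1+\ep)ne|\leq\ep n/8\ . \]
Stop a journey realizing $S(n,\ep)$ when it first reaches distance $(1+\ep)n$. Approximate its starting point and time on a grid of mesh $\ep n/(100d)$, and its direction in a net of mesh $\ep/100$, and prolong its first and last rides slightly. This shows that $S(n,\ep)$ is covered by translates of events $S'(n,e)$, whose number is bounded independently of $n$. By invariance, $\PP(S'(n,e))\geq p'>0$ for all $e$ and all large $n$. This event depends only on the particles in $B(6n)$ at time $0$.

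Let $y\in\Z^d$ with $t-2t^\gamma\leq|y|\leq t+2t^{1/2}$. In view of Lemma \ref{lem:fill}, it suffices to connect every particle starting in $[0,1]^d$ to every particle within $\sqrt d$ of $y$ at time $t$. Put $e=y/|y|$, choose a unit vector $e'\perp e$, and set
\[ n=t^{(1+\gamma)/2}\ ,\quad s=\lfloor t/2\rfloor\ ,\quad z_j=(s-\ep n/4)e+13nj\,e'\ ,\quad1\leq j\leq(t/n)^{1/4}\ . \]
The translates of $S'(n,e)$ by $(s,z_j)$ are independent, so w.o.p.\ one of them occurs. Since $(nj)^2/t=o(n)$, the corresponding journey starts at distance at most $s-\ep n/8+o(n)$ from the origin. It ends at a time $s+\sigma$, at distance from $y$ at most
\[ t-s-n-\tfrac58\ep n+o(n)\leq(t-s-\sigma)-\tfrac38\ep n+o(n)\ . \]
As $t^\gamma=o(n)$, Lemma \ref{lem:fill} supplies the connections at both ends.
\end{proof}

The next proof uses a martingale bound, in the spirit of Kesten's treatment of first passage percolation \cite{Kes}. We apply it to an auxiliary Markov chain of sets.

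\begin{lemma}\label{lem:conc}
Assume that the gas fills the radius $t+t^{1/2}$. There are numbers $\mu_N$ such that, w.o.p.\ as the integer $N$ tends to infinity:
\begin{itemize}
\item[(a)] $|b(N)|\leq\mu_N+CN^{0.95}$ whenever $(a,0)\to(b,N)$ and $a(0)\in[0,1]^d$;
\item[(b)] for each unit vector $e$, some particle $b$ infected at time $N$ satisfies $e\cdot b(N)\geq\mu_N-CN^{0.95}$.
\end{itemize}
\end{lemma}

\begin{proof}
Set $\tau=N^{4/5}$ and $g=N^{1/2}$. Let $A$ be a nonempty finite union of unit lattice cubes, and let $s$ be a time. Call a journey admissible if it takes place during $[s,s+\tau]$, has at most $C_0\tau$ particles, and starts at some $(a,r)$ with
\[ \dist(a(r),A)\leq r-s+1\ . \]
Let $\Phi_s(A)$ be the union of the lattice cubes which meet either the set $\{\dist(\cdot,A)\leq\tau+1\}$, or the closed ball of centre $b(r)$ and radius $s+\tau-r+1$ for the end $(b,r)$ of some admissible journey. The map $\Phi_s$ is increasing. The set $\Phi_s(A)$ contains the $\tau$-neighbourhood of $A$ and lies in its $(C_0+2)\tau$-neighbourhood.

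We claim that the event $\{\Phi_s(A)=A'\}$ depends only on the particles which are outside $A$ at time $s$ and inside $A'$ at time $s+\tau$. A particle which is in $A$ at time $s$ may be discarded: the balls it generates lie in $\{\dist(\cdot,A)\leq\tau+1\}$, and any particle it touches can start an admissible journey. Next, suppose that we have computed $\Phi_s(A)$ from some subset of the particles. Any further particle which starts an admissible journey, or touches one already found, belongs to the computed set at time $s+\tau$. So adding or removing particles which are outside that set at time $s+\tau$ changes nothing. This proves the claim.

Let $A_0$ be the union of the cubes meeting $B(N^{1/5})$, and $A_{k+1}=\Phi_{k\tau}(A_k)$. A line which is in $A_k$ at time $k\tau$ is in $A_{k+1}$ at time $(k+1)\tau$. For prescribed values of the sets, the successive steps thus depend on disjoint sets of lines, and $(A_k)$ is a homogeneous Markov chain.

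\medskip
\emph{Concentration.} Fix $e$. Let $Z_k=\sup_{x\in A_k}e\cdot x$, and let $V_j(A)$ be the expectation of $Z_j$ for the chain started from $A$. This is increasing in $A$. After $q=\lceil C_0\rceil+2$ steps the chain surely contains every possible value $A'$ of $\Phi_0(A)$. Hence
\[ V_j(A)\leq V_j(A')\leq V_{j+q}(A)\leq V_j(A)+C\tau\ . \]
The martingale $i\mapsto V_{k-i}(A_i)$ therefore has increments bounded by $C\tau$. Put
\[ k_0=\lfloor N/(\tau+g)\rfloor-1\ ,\qquad k_1=\lceil N/\tau\rceil\leq k_0+4\ . \]
By Azuma's inequality, w.o.p.\ both $Z_{k_0}$ and $Z_{k_1}$ are within $N^{0.95}$ of $\mu_N(e):=\E Z_{k_1}$.

\medskip
\emph{Comparison from above.} By Lemma \ref{lem:count}, w.o.p.\ every journey of distinct particles which starts in $B(CN)$ at a time $k\tau$, $k\leq k_1$, and lasts $\tau$, has at most $C_0\tau$ particles. By induction, a journey started in $A_0$ is then in $A_k$ at time $k\tau$. Prolonging its last ride, we see that its position at time $N$ satisfies $e\cdot b(N)\leq Z_{k_1}+\tau$. Also $a_0(0)\in A_0$ w.o.p.

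\medskip
\emph{Comparison from below.} We insert pauses of length $g$. Let $t_k=k(\tau+g)$ and $A'_0=A_0$. Let $B_k$ be the union of the cubes meeting the closed $g$-neighbourhood of $A'_k$, and put $A'_{k+1}=\Phi_{t_k+g}(B_k)$. As before this is a Markov chain, and by monotonicity it stochastically dominates $(A_k)$.

W.o.p.\ the filling hypothesis applies to all starting points in $B(CN)$ and all pairs of integer times in $[0,N]$ which are at least $g/2$ apart. Its margin $(g/2)^{1/2}$ is much larger than $N^{1/5}$. Rounding the times, we get the following rule: if $b$ is infected at time $r$, and
\begin{equation}\label{rule}
r+g\leq r'\leq N\ ,\qquad|a(r')-b(r)|\leq r'-r+O(N^{1/5})\ ,
\end{equation}
then $a$ is infected at time $r'$.

We show by induction on $k\leq k_0$ that for each $x\in A'_k$ there is a particle $b$, infected at a time $r\leq t_k$, with
\begin{equation}\label{covered}
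|x-b(r)|\leq t_k-r+C(N^{1/5}+k)\ .
\end{equation}
For $k=0$ take $(a_0,0)$. If \eqref{covered} holds at step $k$, then by \eqref{rule} every admissible journey of the next step starts from an infected particle. So all the balls defining $A'_{k+1}$ are centred at infected particles. This gives \eqref{covered} at step $k+1$, since the error grows by at most $1+2\sqrt d$.

Finally, w.o.p.\ there is a particle at time $N$ within $N^{1/5}$ of the extreme point of $A'_{k_0}$ in the direction $e$. By \eqref{rule} and \eqref{covered} it is infected.

\medskip
Let $D_N(e)$ be the maximum of $e\cdot b(N)$ over the particles infected at time $N$. We have shown that $|D_N(e)-\mu_N(e)|\leq2N^{0.95}$ w.o.p., uniformly in $e$, and that the upper bound holds for all journeys from $A_0$. The law of $D_N(e)$ does not depend on $e$. If $\mu_N$ is a median of this law, then $|\mu_N(e)-\mu_N|\leq2N^{0.95}$ for large $N$. A net of directions of mesh $1/N$ gives (a) and (b).
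\end{proof}

\begin{proof}[Proof of Theorem \ref{the:shape}]
Speeds are bounded and infection is permanent, so we may restrict to integer times. Lemma \ref{lem:fill} gives $\liminf R^-(t)/t\geq1$. This settles the first case of Lemma \ref{lem:alt}, with $c_*=1$.

In the second case we use Lemma \ref{lem:conc}. Let $N^2\leq N'\leq N^4$. Cut a journey of duration $N'$ into pieces of duration $N$, prolonging the last one, and apply (a) to all possible starting cubes. Since $|\mu_N|\leq CN$, we obtain
\[ \mu_{N'}/N'\leq\mu_N/N+CN^{-0.05}\ . \]
Iterating along $N,N^2,N^4,\dots$ extends this to all $N'\geq N^2$, with a larger $C$. Hence $\mu_N/N$ converges to some $c_*$. Then (a) gives \eqref{upper}, and so $c_*\geq1$.

By (a) and (b), for every $e$ there is a particle infected at time $N$ within $o(N)$ of $c_*Ne$, uniformly in $e$. Given $y$ with $t/2\leq|y|\leq(1-\ep)c_*t$, apply this with $e=y/|y|$ and $N=\lceil|y|/c_*\rceil$. Since $t-N\geq\ep t/2$, Lemma \ref{lem:fill} shows that all particles near $y$ at time $t$ are infected. Thus $\liminf R^-(t)/t\geq c_*$.

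In both cases \eqref{upper} holds for every starting particle. Monotonicity in $\lambda$ follows by thinning.
\end{proof}

\section{The speed at low density}\label{sec:speed}

In this section we prove Theorem \ref{the:speed}. We work in the frame moving at speed one in the direction $e_1$. The \emph{height} of a space-time point $(t,x)$ is $h=x_1-t$, and its \emph{lateral position} is $y=(x_2,\dots,x_d)$. Along a line with $\theta:=|v-e_1|$,
\begin{equation}\label{kin}
\dot h=-\theta^2/2\ ,\qquad|\dot y|\leq\theta\ .
\end{equation}
Moreover $m\{\theta\leq r\}\leq Cr^{d-1}$. Riding loses height, and a jump gains at most $1$. The question is whether a token can gain height linearly in time.

\subsection{Lower bound in dimension 2}

Two nearly parallel lines stay close for a long time, so that a third line can serve as a relay between them. We iterate this remark. Each iteration multiplies the effective contact distance by $3/2$ and costs a factor $\lambda^2$ in angle.

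Only lines with $v_1>0$ are used here. We call $u=v_2$ the slope, so that $\dot y=u$ and $|\dot h|\leq u^2$. At any given time, the variables $(h,y,u)$ have intensity at least $\lambda/2\pi$. Set $Y_0=1/2$, $T_0=0$, and
\[ u_k=\lambda^{2k+2}\ ,\qquad H_k=\frac12\Big(\frac32\Big)^k\ ,\qquad Y_{k+1}=\frac1{100\,u_k}\ ,\qquad T_{k+1}=\frac{Y_{k+1}}{10\,u_{k+1}}\ . \]

\begin{lemma}\label{lem:relay}
Let $\lambda$ be small and $k\geq0$. Let $a,b$ be lines with slopes in $[-u_k,u_k]$. Suppose that at time $s$ their heights differ by at most $H_k$ and their lateral positions by at most $Y_k$. With probability at least $1-(2^k-1)e^{-c/\lambda}$, there is a journey $(a,s)\to(b,s+T_k)$ whose intermediate particles have $|u|>u_k$, and which stays within $3H_k$ in height and $10Y_k$ laterally of its starting point.
\end{lemma}

\begin{proof}
For $k=0$ the lines are in contact. Assume the result for $k$, and let $a,b$ satisfy the hypotheses for $k+1$. During $[s,s+T_{k+1}]$ their heights change by at most $\lambda^2$, and $|y_b-y_a|\leq2Y_{k+1}$. The affine function $y_b-y_a$ has a constant sign on one half $J$ of this interval. By symmetry we take it nonnegative there.

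Consider the lines $\ell$ with slope in $[u_k/2,u_k]$ such that, at some time $s_1$ in the first half of $J$, we have $y_\ell=y_a$ and $h_\ell$ is within $1/100$ of the mean of $h_a(s)$ and $h_b(s)$. They have measure at least $c\lambda u_k^2T_{k+1}\geq c/\lambda$. Except with probability $e^{-c/\lambda}$, one of them is a particle. We choose it independently of the particles with $|u|>u_k$.

We have $y_\ell=y_b$ at a time $s_2\in[s_1,s_1+8Y_{k+1}/u_k]$. Let $s_3=\max(s_2,s_1+T_k)$. Then
\[ |y_\ell(s_3)-y_b(s_3)|\leq2u_kT_k\leq Y_k\ ,\qquad s_3+T_k\leq s+T_{k+1}\ . \]
Between $s_1$ and $s_3$ the line $\ell$ loses at most $0.08+\lambda^2$ in height. So its height differs from that of $a$ at time $s_1$, and from that of $b$ at time $s_3$, by at most $\frac34H_k+0.1\leq H_k$.

Apply the induction hypothesis to $(a,\ell)$ at time $s_1$ and to $(\ell,b)$ at time $s_3$. The resulting journey stays within $4H_k\leq3H_{k+1}$ in height, and within $9Y_{k+1}+10Y_k\leq10Y_{k+1}$ laterally. Adding the three probabilities of failure gives the stated bound.
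\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{the:speed}(i)]
Let $K$ be the least integer with $H:=H_K\geq1/\lambda$, so that $K\leq C|\log\lambda|$. Put
\[ u=u_K\ ,\qquad\tau=\frac{H}{100u^2}\ ,\qquad Y=\frac{u\tau}2\ . \]
For small $\lambda$ we have $T_K\leq\tau/10$ and $10Y_K\leq Y/2$. Let $t_0=0$, and let $t_{j+1}-t_j$ be $\tau$ for even $j$ and $2\tau$ for odd $j$.

Consider the oriented lattice with vertices $(j,i)$, $i+j$ even, and edges from $(j,i)$ to $(j+1,i\pm1)$. To such an edge attach the set of lines with
\[ |y(t_j)-iY|\leq\frac Y{100}\ ,\qquad|y(t_{j+1})-(i\pm1)Y|\leq\frac Y{100}\ ,\qquad\Big|h(t_j)-\frac{jH}4\Big|\leq\frac H8\ . \]
It has measure at least $c\lambda HYu\geq c/\lambda$. We select one particle in each nonempty set.

The slopes of these lines are within two percent of $\pm u/2$ for even $j$, and of $\pm u/4$ for odd $j$. Hence two lines attached to an edge entering $(j,i)$ and to an edge leaving it have slopes differing by at least $u/5$. Their lateral positions therefore coincide at a time within $\tau/20$ of $t_j$. At that time their heights differ by at most $H$, and Lemma \ref{lem:relay} applies.

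For $j\geq1$, call $(j,i)$ open if its four adjacent edges have selected particles, and the four connections of Lemma \ref{lem:relay} from the entering to the leaving ones exist. The intermediate particles are independent of the selected ones. So a vertex is open with probability at least $1-C2^Ke^{-c/\lambda}$, which tends to $1$ as $\lambda\to0$.

The state of $(j,i)$ depends only on the particles which meet the region
\[ |t-t_j|\leq\tau\ ,\qquad|h-jH/4|\leq4H\ ,\qquad|y-iY|\leq Y\ . \]
Suppose that one line meets the regions of $(j,i)$ and $(j',i')$. Since its height does not increase, $|j-j'|\leq32$. By \eqref{kin}, its lateral displacement between the two regions is then at most $C\sqrt{H\tau}\leq CY$, so $|i-i'|\leq C$. The range of dependence is thus bounded by an absolute constant.

By \cite{LSS}, a field with bounded range of dependence and marginals close to one dominates an independent field with density close to one. For small $\lambda$ there is therefore, with positive probability, an infinite oriented path of open vertices. It yields an infinite journey whose height at time $t_j+\tau/2\leq2j\tau$ is at least $jH/4-H$. By \eqref{upper},
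\[ c_*-1\geq\frac H{8\tau}\geq u_K^2=\lambda^{4K+4}\geq\exp(-C\log^2\lambda)\ . \]
By monotonicity, $c_*>1$ for all $\lambda\in(0,\lambda_c)$.
\end{proof}

\subsection{Upper bound in dimension 2}

Counting journeys in expectation overestimates the speed, because many different relays can join the same two lines. We introduce the particles scale by scale, in decreasing order of $\theta$, and at each scale we use the fact that a probability is at most one.

For a space-time displacement $\Delta=(\Delta t,\Delta h,\Delta y)$ and $\vartheta>0$, put
\[ p_\vartheta(\Delta)=\tfrac18\big(\vartheta^2|\Delta t|+\vartheta|\Delta y|\big)\ . \]
By \eqref{kin}, a ride on a line with $\theta\geq\vartheta$ satisfies
\begin{equation}\label{ride}
\Delta h+p_\vartheta(\Delta)\leq-\theta^2\Delta t/4\ .
\end{equation}

\begin{proof}[Proof of the upper bound in Theorem \ref{the:speed}(i)]
Let
\[ \Lambda=\lfloor\lambda^{-1/10}\rfloor\ ,\qquad\theta_k=2\Lambda^{-k}\ ,\qquad K=\lfloor\log_2\Lambda\rfloor\ , \]
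and let $\omega_k$ be the set of particles with $\theta>\theta_k$. In particular $\omega_0$ is empty. Tile space-time by \emph{$k$-cells}, with sides $4^k\theta_k^{-2}$, $4^k$ and $4^k\theta_k^{-1}$ in the coordinates $t$, $h$ and $y$. A $(k+1)$-cell consists of $64\Lambda^3$ cells of level $k$.

Say that $(t,x)$ is linked to $(t',x')$ through a set of particles if these particles carry a journey which starts within distance $1$ of $x$ at time $t$ and ends within distance $1$ of $x'$ at time $t'$. We also allow the empty link, when $t=t'$ and $|x-x'|\leq1$. For $k$-cells $Q,Q'$, let $P_k(Q,Q')$ be the probability that a point of $Q$ is linked to a point of $Q'$ through $\omega_k$. Define
\[ W_k(Q,Q')=\sup_{\Delta\in Q'-Q}\exp\Big(4^{-k}\big(\Delta h+p_{\theta_{k+1}}(\Delta)\big)\Big)\ . \]
This weight is submultiplicative along sequences of cells. We claim that, for small $\lambda$ and all $k\leq K$,
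\begin{equation}\label{ind2}
\sum_{Q'}W_k(Q,Q')P_k(Q,Q')\leq\Lambda^2\ .
\end{equation}
For $k=0$ the sum is bounded by an absolute constant. Assume \eqref{ind2} for some $k<K$.

The lines with $\theta\leq\theta_k$ which meet a given $k$-cell have measure at most $C\lambda16^k\leq C\lambda\Lambda^4$. Such a line visits boundedly many $k$-cells in each time layer. If it also has $\theta>\theta_{k+1}$, then by \eqref{ride} the cells which it visits afterwards have total weight at most
\[ C\sum_{i\geq0}e^{-i/(4\Lambda^2)}\leq C\Lambda^2\ . \]
A link through $\omega_{k+1}$ consists of $j\geq0$ rides on distinct particles of $\omega_{k+1}\setminus\omega_k$, and of $j+1$ disjoint links through $\omega_k$. Apply the Mecke formula to the former and the BK inequality to the latter. If $\widetilde P$ denotes the probability of a link between $k$-cells through $\omega_{k+1}$, we get
\begin{equation}\label{series}
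\sum_{Q'}W_k(Q,Q')\widetilde P(Q,Q')\leq\sum_{j\geq0}\Lambda^{2(j+1)}(C\lambda\Lambda^6)^j\leq2\Lambda^2\ .
\end{equation}

Now let $Q,Q'$ be $(k+1)$-cells whose indices in $(t,h,y)$ differ by $(i,n,l)\in\Z^3$. Summing \eqref{series} over the $k$-cells of $Q$ gives
\[ P_{k+1}(Q,Q')\leq\min\big(1,\ C\Lambda^5e^{-4n-(|i|+|l|)/2}\big)\ . \]
On the other hand $W_{k+1}(Q,Q')\leq Ce^{n+(|i|+|l|)/16}$. Since $\sum_{n\in\Z}e^n\min(1,De^{-4n})\leq CD^{1/4}$ for all $D>0$, the sum in \eqref{ind2} at level $k+1$ is at most
\[ C\Lambda^{5/4}\sum_{i,l}e^{-(|i|+|l|)/16}\leq\Lambda^2\ . \]
This proves the claim.

At level $K$ we add all the remaining particles at once, using the weight
\[ W'(Q,Q')=\sup_{\Delta\in Q'-Q}\exp\big(4^{-K}(\Delta h-\theta_K^2\Delta t)\big)\ . \]
For cells which can be linked, $W'\leq CW_K$. The cells visited during a ride with $\theta\leq\theta_K$ have total weight at most $C$. So the series analogous to \eqref{series} converges, its ratio being $C\lambda\Lambda^6$. It follows that almost surely $\Delta h-\theta_K^2\Delta t$ is bounded above over all journeys starting in a given cell. By Theorem \ref{the:shape} there are infected particles at $c_*te_1+o(t)$. Hence
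\[ c_*-1\leq\theta_K^2=4\Lambda^{-2K}\leq\exp(-c\log^2\lambda)\ .\qedhere \]
\end{proof}

\subsection{Dimension 3 and higher}

When $d\geq3$ the lateral space has dimension at least two, and the lateral trajectories of two nearly parallel lines usually miss each other. To take advantage of this we estimate links between lines rather than between cells.

\begin{proof}[Proof of Theorem \ref{the:speed}(ii)]
Let $q=2d$, and let $D$ be a large integer to be chosen. Put
\[ \Lambda_k=2^{Dq^k}\ ,\qquad\theta_0=2\ ,\qquad\theta_{k+1}=\theta_k/\Lambda_k\ ,\qquad T_k=\theta_k^{-2}\ . \]
Then $\theta_k^{3-d}\leq\Lambda_k^{1/2}$. As before, $\omega_k$ is the set of particles with $\theta>\theta_k$. We use the submultiplicative weights
\[ W_k(\Delta)=\exp\big(\Delta h+2^{-k}(\Delta h)_++p_{\theta_k}(\Delta)\big)\ , \]
which decrease with $k$. In this proof the constants $C$ depend only on $d$.

Let $a,b$ be lines with $\theta\leq\theta_k$, and let $i\geq0$. Denote by $G_k(a,b,i)$ the probability that there is a journey from $a$ to $b$ whose intermediate particles, if any, are in $\omega_k$, whose first contact is in $[0,T_k)$, and whose last contact is in $[iT_k,(i+1)T_k)$. We call such a journey a $k$-link, as well as its translates by multiples of $T_k$. Its displacement $\Delta$ is measured from $(0,a(0))$ to $(iT_k,b(iT_k))$. Define
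\[ \sigma_k=\lambda\theta_k^2\ \sup_{a,\,v_b}\ \sum_{i\geq0}\int_{\R^d}W_k(\Delta)\,G_k(a,b,i)\,dx_b\ . \]
A $0$-link is a direct contact, so $\sigma_0\leq C\lambda$. We shall prove that, if $1\leq r\leq\Lambda_k/8$ and $C\sigma_k\log\Lambda_k\leq1/2$, then
\begin{equation}\label{rec}
\sigma_{k+1}\leq C\Big(\sigma_k^2\log\Lambda_k+\sigma_ke^{-r/2}+\lambda\,r^{d-2}e^{2^{k+1}r}\Lambda_k^{-1/2}\Big)\ .
\end{equation}

A $(k+1)$-link from $a$ to $b$ consists of $j\geq0$ rides on distinct particles of $\omega_{k+1}\setminus\omega_k$, and of $j+1$ $k$-links with disjoint intermediate particles. There are $\Lambda_k^2$ choices for the interval of length $T_k$ in which it leaves $a$, and $\theta_{k+1}^2\Lambda_k^2=\theta_k^2$. Its displacement is the sum of those of the $k$-links, of rides lasting multiples of $T_k$, and of two corrections along $a$ and $b$. The corrections last less than $T_{k+1}$, so their weights $W_{k+1}$ are bounded.

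\medskip
\emph{Links with $j\geq1$.} By \eqref{ride}, the sum of $W_{k+1}$ over the possible durations of one ride is at most
\[ \sum_{n\geq0}e^{-\theta^2nT_k/4}\leq C\theta_k^2/\theta^2\ . \]
Since $d\geq3$,
\[ \int_{\theta_{k+1}<\theta\leq\theta_k}\theta^{-2}\,dm\leq C\log\Lambda_k\ . \]
Use the Mecke formula and the BK inequality, and integrate the lines from the last to the first. Each of the $j$ particles, together with the $k$-link leading to it, contributes a factor $C\sigma_k\log\Lambda_k$. The total contribution to $\sigma_{k+1}$ is at most $C\sigma_k\sum_{j\geq1}(C\sigma_k\log\Lambda_k)^j$. This gives the first term of \eqref{rec}.

\medskip
\emph{Long links with $j=0$.} Suppose that the displacement of the single $k$-link satisfies
\[ 2^{-k}(\Delta h)_++p_{\theta_k}(\Delta)>r\ . \]
Then $W_{k+1}(\Delta)\leq e^{-r/2}W_k(\Delta)$. This gives the second term.

\medskip
\emph{Short links with $j=0$.} In the remaining case the $k$-link has
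\[ \Delta h\leq2^kr\ ,\qquad\Delta t\leq8rT_k\ ,\qquad|\Delta y|\leq8r/\theta_k\ . \]
We bound the probability by one and measure the set of possible lines $b$. The affine function $y_b-y_a$ has speed at most $2\theta_{k+1}$, and it must enter the ball of radius $9r/\theta_k$ in $\R^{d-1}$ during $[0,2T_{k+1}]$. Its initial value thus lies in a set of measure at most $C(r/\theta_k)^{d-2}/\theta_{k+1}$. At level $k+1$ only the indices $i=0,1$ occur, with $p_{\theta_{k+1}}\leq C$ and a height difference at most $2^kr+C$. The integral of $W_{k+1}$ over these heights is at most $Ce^{2^{k+1}r}$. So the contribution is at most
\[ C\lambda\,r^{d-2}e^{2^{k+1}r}\,\theta_k^{3-d}\Lambda_k^{-1}\ , \]
and \eqref{rec} is proved.

\medskip
Fix $C_1\geq1$ with $\sigma_0\leq C_1\lambda$. Choose $r$ so that the second term of \eqref{rec} is at most $\sigma_k/3q$. Then choose $D$ so that $\Lambda_0\geq8r$ and the third term is at most $\lambda q^{-k-1}/3$ for all $k$. If $\sigma_k\leq C_1\lambda q^{-k}$, then $\sigma_k\log\Lambda_k\leq C_1D\lambda$. For small $\lambda$ the inequality \eqref{rec} therefore applies, and its first term is at most $\sigma_k/3q$. By induction,
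\begin{equation}\label{sigma}
\sigma_k\leq C_1\lambda q^{-k}\qquad\text{for all }k\ .
\end{equation}

Suppose now that $c_*>1+\ep$ for some $\ep>0$. Take $t=\theta_k^{-1/2}$ with $k$ large, so that $t<T_k$. By Theorem \ref{the:shape}, with probability tending to one, some particle infected at time $t$ has height at least $\ep t$, and all particles infected by then started in $B((c_*+2)t)$. The probability that this ball contains a particle outside $\omega_k$ is $O(t^d\theta_k^{d-1})=O(t^{2-d})$.

Let $a$ be the line with velocity $e_1$ and $a(0)=0$. It is in contact with $a_0$ at time $0$ with a fixed positive probability. So, with probability bounded below, $a$ has a $k$-link to every line $b$ of velocity $e_1$ with $x_b$ in some unit ball at heights at least $\ep t-1$. By Fubini's theorem, $\sigma_k$ is at least a positive constant times $t^{-4}e^{\ep t}$. This contradicts \eqref{sigma}.
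\end{proof}

\section{Extension to Maxwellian velocities}

When $m$ is Gaussian, about $t^d$ particles are within reach by time $t$, and the largest of their speeds is close to
\[ u(t)=\sqrt{2d\log t}\ . \]
We show that the infection can board such a particle early, and that the jumps are then negligible.

\begin{proof}[Proof of Theorem \ref{the:maxwell}]
Fix a small $\ep>0$.

\medskip
\emph{Upper bound.} Let $T$ be a power of two and $V=(1+\ep)u(T)$. By \eqref{flux}, the expected number of particles of speed larger than $V$ which visit $B(T\log T)$ during $[0,T]$ is at most
\[ T^{d-d(1+\ep)^2+o(1)}\ . \]
This is summable over powers of two. Almost surely there are no such particles for all large $T$.

Apply Lemma \ref{lem:count} to each lattice cube and each integer $t\in(T/2,T]$. Almost surely, for large $t$, every journey from $(a_0,0)$ which lasts at most $t$ and uses only speeds at most $V$ stays in the ball of radius
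\[ |a_0(0)|+\big((1+\ep)V+C_\ep\big)t<T\log T-1\ . \]
Such a journey cannot touch a faster particle, so the bound holds for all journeys. Hence $\limsup R^+(t)/(tu(t))\leq(1+\ep)^2$ along the integers.

\medskip
\emph{Lower bound.} By Lemma \ref{lem:fill}, w.o.p.\ all particles in $B(\ep t/2)$ at time $\ep t$ are infected. Let $y\in\Z^d$ with $|y|\leq(1-3\ep)tu(t)$, and put $w=y/((1-2\ep)t)$. For large $t$ we have $|w|+\ep/8\leq(1-\ep)u(t)$. The lines which are in $B(\ep t/8)$ at time $\ep t$ and have velocity within $\ep/8$ of $w$ thus have measure at least
\[ c\,t^d\,t^{-d(1-\ep)^2}\geq ct^{\ep}\ . \]
W.o.p., for every such $y$, one of these lines is a particle. It is infected, and at time $(1-\ep)t$ it lies within $\ep t/4$ of $y$. By Lemma \ref{lem:fill} again, all particles within $\sqrt d$ of $y$ are infected at time $t$. Hence $\liminf R^-(t)/(tu(t))\geq1-3\ep$ along the integers.

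By the first part of the proof, the particles concerned move by $O(u(t))$ per unit time. So both bounds extend to real times. Letting $\ep\to0$ completes the proof.
\end{proof}

\end{document}
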